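# Sharp ramification bounds for fields of moduli of three-point covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a Galois cover of $\mathbb P^1$ with group $G$, branched at three points, and let $p^n$ exactly divide $|G|$. We prove that the upper ramification groups at $p$ of the field of moduli of $f$ vanish beyond $n-1$. This holds for every $G$ and $p$, and it is sharp. The cases $n=0$ and $n=1$ are theorems of Beckmann and Wewers. It follows that the different of the field of moduli divides $|G|$. The same ramification bound holds for the components of all Hurwitz spaces.

## 1. Results

A *$G$-curve* is a smooth projective connected curve with a faithful action of the finite group $G$. A *three-point $G$-cover* is a $G$-curve $Y$ over $\overline{\mathbb Q}$ with a quotient map $f:Y\to\mathbb P^1$ branched exactly at $0,1,\infty$. Its field of moduli $\mathbb Q(f)$ is the fixed field of the stabilizer of its isomorphism class in $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$.

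We say that a field extension has *break $\le c$ at $p$* if the ramification groups above $p$ of its Galois closure vanish for all $u>c$, in the upper numbering of [Se]. Thus break $\le-1$ means unramified, and break $\le 0$ means tame. Let $P$ be a Sylow $p$-subgroup of $G$, of order $p^n$.

**Previous results.**

* If $n=0$, then $p$ is unramified in $\mathbb Q(f)$ (Beckmann [Be]).
* If $n=1$, then $p$ is at most tamely ramified (Wewers [We], building on Raynaud [R2]).
* If $P$ is cyclic and $G$ is $p$-solvable, then the break is $<n$ (Obus [O1]).
* The break is also $<n$ if $P$ is cyclic, $|N_G(P)/Z_G(P)|=2$, and some branching index is prime to $p$, with $p\neq3$ if only one is (Obus [O2]).

To my knowledge, no general bound of this kind was known for other cyclic $P$, or for noncyclic $P$.

**New results.** Assume $n\ge1$ and put $\nu=1/(p-1)$. Let $\mu$ be the least integer such that the subgroups of $P$ of index at most $p^\mu$ have trivial intersection. If $P$ is abelian, $p^\mu$ is its exponent. If $G\subset S_d$, then $p^\mu\le d$. Put
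$$c(G)=\min(n-1,\ \mu-1+\nu).$$
Let $K_0$ be the completed maximal unramified extension of $\mathbb Q_p$. Write $\Gamma_K$ for the absolute Galois group of a field $K$.

**Theorem A.** *For every three-point $G$-cover $f$, the field $\mathbb Q(f)$ has break $\le c(G)\le n-1$ at $p$. Moreover, the $G$-cover $f$ has a model with stable reduction over a finite extension of $K_0$ of break $\le c(G)$.*

The bound $n-1$ is attained by $y^{p^n}=x(1-x)$ for all $p^n>2$. The field of moduli of this $G$-cover is $\mathbb Q(\zeta_{p^n})$.

**Corollary B.**

1. *The different of $\mathbb Q(f)$ divides $|G|$, and its root discriminant is less than $|G|$.*
2. *The compositum of the fields of moduli of all Belyi maps of degree at most $d$, Galois or not, has break $\le\lfloor\log_pd\rfloor-1+\nu$ at each $p\le d$. Its root discriminant is at most*
$$\mathrm{lcm}(1,\dots,d)\prod_{p\le d}p^{1/(p-1)}=e^{(1+o(1))d}.$$

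The break in (2) is attained for $d=6$, $p=3$ by the well-known plane trees with field of moduli $\mathbb Q(\sqrt[3]2)$ [LZ, §2.2].

Theorem A comes from a result with no restriction on the base curve or the branch points.

**Theorem C.** *Let $Y$ be any $G$-curve over $\overline{K}_0$, and let $\sigma\in\Gamma_{K_0}^u$ with $u>c(G)$. Then $Y$ and $Y^\sigma$ are fibres of a smooth family of $G$-curves over a connected $\overline K_0$-scheme. Hence the field of definition of every geometric component of a Hurwitz space of $G$-curves has break $\le c(G)$ at $p$.*

For individual covers of a fixed curve we obtain a nonabelian form of Fontaine's bound.

**Theorem D.** *Let $K/K_0$ have finite degree $e$. Let $X$ be a smooth projective curve over $\mathcal O_K$, and $\Sigma$ a finite set of disjoint sections. If $u>e(\mu+\nu)-1$, then $\Gamma_K^u$ fixes the isomorphism class of every connected $G$-cover of $X_{\overline K}$ unramified outside $\Sigma$.*

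For multiplication by $p^k$ on an elliptic curve, this is exactly the bound of [Fo].

**Method.** We do not determine the stable reduction. An element $\sigma\in\Gamma_K^u$ is joined to the identity by a $p$-adic disc of approximate field embeddings. This view of ramification comes from [De], [Fo] and [AS]. Transporting $Y$ along the disc gives an approximate family, which we correct to an exact one. The accuracy needed is the splitting radius of the cover over generic discs, an invariant studied in [DR] and [Te].

This suffices unless $P$ is cyclic. In that case we treat the most inseparable components using a Kummer generator, in the spirit of the deformation data of [We], and then glue.

## 2. A disc joining $1$ to $\sigma$

Normalize $v(p)=1$. Fix $K/K_0$ of finite degree $e$, an element $\sigma\in\Gamma_K^u$ with $u>0$, and a rational number $b$ with
$$0<b<(u+1)/e .$$

Let $L/K$ be a finite Galois extension, with ring of integers $R$ and uniformizer $\pi$. We take $L$ so large that it contains the $p^n$-th roots of unity, that all curves, models and functions chosen below are defined over it, and that the finitely many rational numbers used as valuations lie in $v(L^\times)$. These choices do not depend on the ring $A$ constructed next. We assume $\sigma\pi\neq\pi$, since otherwise our assertions about $\sigma$ are trivial.

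Write $R=\mathfrak S/(E)$, where $\mathfrak S=\mathcal O_K[[x]]$ and $E$ is the minimal polynomial of $\pi$. If $v(\pi^j)=a$, put $\pi_a=\pi^j$ and $x_a=x^j$.

**Lemma 2.1.** *There are a finite extension $R'$ of $R$, a nonzero $t_1\in\mathfrak m_{R'}$, and a local $\mathcal O_K$-homomorphism $\mathfrak S\to A=R'[[T]]$ with the following properties. The image of $x$ lies in $\pi A^\times$. It equals $\pi$ at $T=0$ and $\sigma\pi$ at $T=t_1$. The image of $E$ lies in $\pi_b\,gA$, where $g=T(T-t_1)$.*

*Proof.* Let $\varphi$ be the Herbrand function of $L/K$. Choose a rational $i>0$ with $eb-1\le\varphi(i)<u$. Choose $R'$ containing an element $\lambda$ with $v(\lambda)=(i+1)v(\pi)$, and send $x$ to $\pi+\lambda T$. Since $\varphi(i)<u$, the element $t_1=(\sigma\pi-\pi)/\lambda$ has positive valuation. By [Se, IV §3, Lemma 3], the polynomial $E(\pi+\lambda T)$ has Gauss valuation
$$\sum_{\tau\in\mathrm{Gal}(L/K)}\min\big(v(\pi-\tau\pi),v(\lambda)\big)=\frac{\varphi(i)+1}{e}\ge b .$$
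It vanishes at $0$ and $t_1$, so it is divisible by $\pi_bg$. ∎

Put $J_a=\pi_agA=x_agA$. We use the same symbol for the ideal it generates in an $A$-algebra. The lemma gives a map $R\to A/g$ which is the inclusion at $T=0$ and is $\sigma$ at $T=t_1$. Base change from $R$ to $A/g$ always refers to this map. Constants such as $\pi$ or $\zeta$, viewed in $A$, are elements of $R'$.

Call a power series with integral coefficients *invertible* if it has zero constant term and unit linear coefficient. Over a complete $A$-algebra $C$, such a series permutes $gC$. For example, $(1+\pi_a\theta)^p=1+p\pi_a\Psi(\theta)$ with $\Psi$ invertible if $a\ge\nu$. Hence
$$1+J_{a+1}=(1+J_a)^p\qquad(a\ge\nu).\tag{2.1}$$

**Lemma 2.2.** *Suppose $b=n+\epsilon$ with $\epsilon>0$. If $\tilde\zeta\in\mathfrak S$ lifts a primitive $p^n$-th root of unity $\zeta\in R$, then $\tilde\zeta\equiv\zeta \pmod{J_{\nu+\epsilon}}$ in $A$.*

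*Proof.* Let $\Phi$ be the cyclotomic polynomial. We have $v(\Phi'(\zeta))=n-\nu$, and $v(\zeta-\zeta')\le\nu$ for its other roots $\zeta'$. So $\Phi(\zeta+\pi_{\nu+\epsilon}\theta)=\pi_b\Psi(\theta)$ with $\Psi$ invertible. As $\Phi(\tilde\zeta)\in J_b$, some $\theta\in gA$ satisfies $\Phi(\zeta+\pi_{\nu+\epsilon}\theta)=\Phi(\tilde\zeta)$. Both arguments are series in $T$ with constant term $\zeta$, and $\Phi'(\zeta)\ne0$. They are therefore equal. ∎

## 3. Charts and deformations

Let $Y$ be a $G$-curve over $\overline K$. Mark a nonempty finite $G$-stable set of points which contains the ramification points and makes $Y$ stable. Take the stable marked model over $R$, and blow up to subdivide each edge of the dual graph at its midpoint. Call the result $\mathcal Y$. Further $G$-equivariant subdivisions are allowed.

The quotient of $\mathcal Y$ by any subgroup is semistable [R1, Appendice]. Because of the subdivision, its components are smooth and nodes map to nodes. Smooth points map to smooth points, and the images of the marks are disjoint sections. Put $\mathcal X=\mathcal Y/G$, with quotient map $f$. We identify all these models with their formal completions.

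A *chart* is a connected affine open $\mathrm{Spf}\,B$ which is étale over one of the following:

* (i) $R\langle s^{\pm1}\rangle$, where the chart contains no mark;
* (ii) $R\langle s\rangle$, where $s=0$ is a single section and is the only mark;
* (iii) $R\langle s,s'\rangle/(ss'-\pi^k)$, where the chart contains one node and no mark.

Charts form a basis of the topology, and $B$ is a normal domain. Let $M(B)=B[1/\pi s]^\times$. This group is generated by $B^\times$, $\pi$ and $s$, and does not depend on the coordinate $s$.

Replacing $R,\pi$ by $\mathfrak S,x$ and lifting the étale algebra gives a complete flat $\mathfrak S$-algebra $\tilde B$ with $\tilde B/E=B$. Put $B_A=\tilde B\hat\otimes_{\mathfrak S}A$. This is a domain, and $B_A/g$ has no $p$-torsion. Let $M(\tilde B)$ and $M(B_A)$ be generated by the units, $x$ and $s$. All maps are required to respect the groups $M$.

Let $B_0\to B$ be a map of charts, and let $z$ be the coordinate of $B_0$. By étaleness, each lift to $M(\tilde B)$ of the image of $z$ determines a unique lift $\tilde B_0\to\tilde B$. In case (iii), the image of $z'$ is dictated by $zz'=x^k$. In particular, $\tilde B$ is independent of $s$ up to isomorphism. Likewise, two maps $B_{0,A}\to B_A$ are equal if they agree on $z$ and modulo $g$.

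The whole of $\mathcal X$ has a lift over $\mathfrak S$ that is locally of this form. To get one, lift the smooth affine complement of the nodes and marked points, and glue to it one lifted chart around each such point. Fix such a lift, and let $\mathcal X_A$ be its base change to $A$.

A *deformation* of an open $\mathcal U\subset\mathcal Y$ is a formal $A$-scheme lifting $\mathcal U\otimes_RA/g$ which is locally isomorphic to $\mathrm{Spf}\,B_A$. Isomorphisms of deformations are the identity modulo $g$. The marks lift to sections. The automorphisms of the deformation $B_A$ are the maps
$$\tau_t:\ s\mapsto s(1+t),\quad s'\mapsto s'/(1+t)\qquad(t\in gB_A).$$
We call them *small*.

In §6 we need functions with $p$-adic exponents. In each of $B$, $\tilde B$, $B_A$, let $U$ be the group of units congruent to $1$ modulo the maximal ideal of the base ring. It is a $\mathbb Z_p$-module. Put
$$\mathbf M=(M\otimes\mathbb Z_p)/\ker(U\otimes\mathbb Z_p\to U).$$
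This is an extension of $(M/U)\otimes\mathbb Z_p$ by $U$, and $M/U$ is the same for all three rings. So each $\phi\in\mathbf M(B)$ has a lift $\tilde\phi\in\mathbf M(\tilde B)$, unique up to $1+E\tilde B$.

For $0\le a\le b$, an *$a$-lift* of $\phi$ is an element of $\tilde\phi\cdot(1+J_a)\subset\mathbf M(B_A)$. This notion does not depend on $\tilde\phi$. It applies equally with $M$ in place of $\mathbf M$.

Finally, the formula for $\tau_t$, with $t$ a variable, defines a Taylor homomorphism $B\to B[[t]]$, written $\xi\mapsto\xi[t]$. For $\phi\in M(B)$, write
$$\phi[t]/\phi=1+\sum_{i\ge1}(D_i\phi)\,t^i .$$
Then $D_i\phi\in B$ and $D_1\phi=d\log\phi/d\log s$. This definition extends $\mathbb Z_p$-linearly to $\mathbf M(B)$, and also applies over $\mathfrak S$ and $A$.

## 4. Heights

Let $F$ be the completed function field at a generic point of the special fibre of $\mathcal Y$ or of one of its quotients. All these fields have uniformizer $\pi$. A *coordinate* of $F$ is a unit $s$ whose residue is not a $p$-th power. The coordinate of a chart is a constant times a coordinate of $F$.

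For $\phi$ in $F^\times$ or $\mathbf M(B)$, put $\delta_F(\phi)=v(D_1\phi)$. If this number $\delta$ is finite, define the *height*
$$h_F(\phi)=\delta+\max\Big(0,\ \sup_{i\ge2}\frac{\delta-v(D_i\phi)}{i-1}\Big).$$
Thus $h_F(\phi)\le a$ if and only if there are an integral $r$ and an invertible series $\Psi$ with
$$\phi[r\theta]/\phi=1+\pi_a\Psi(\theta).\tag{4.1}$$
One may take $r=\pi_a/D_1\phi$. A change of coordinate substitutes an invertible series for $t$, so it changes neither $\delta_F$ nor $h_F$.

For an extension $F/F_0$ of such fields and a coordinate $z$ of $F_0$, put $\delta(F/F_0)=\delta_F(z)$ and $h(F/F_0)=h_F(z)$. The first number is the valuation of the different. For $\phi$ coming from $F_0$ we have
$$\delta_F(\phi)=\delta_{F_0}(\phi)+\delta(F/F_0).$$
Suppose $F/F_0$ is Galois of degree $p$ with inseparable residue extension. Then $\mathcal O_F=\mathcal O_{F_0}[s]$, so the usual formula for the different shows that
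$$\mathrm{Gal}(F/F_0)\text{ acts trivially on }\mathcal O_F/\pi_{\nu\delta(F/F_0)}.\tag{4.2}$$

**Lemma 4.1.**

1. *With $\delta=\delta_F(\phi)$, we have $v(D_i\phi)\ge\delta-v(i)$ and $h_F(\phi)\le\delta+\nu\min(\delta,1)$.*
2. *If the residue extension of $F/F_0$ has inseparable degree $p^k$, then $\delta(F/F_0)\le k$ and $h(F/F_0)\le k+\nu$.*
3. *If $F$ is the compositum of fields $F_j\supset F_0$, then $h(F/F_0)\le\max_j h(F_j/F_0)$.*
4. *For $F\supset F_1\supset F_0$, we have $h(F/F_0)\le\max\big(h(F_1/F_0),\ \delta(F_1/F_0)+h(F/F_1)\big)$.*
5. *If $F=F_0(y)$ with $\phi=y^{p^k}\in F_0$, and $w\le\min(\delta_{F_0}(\phi),k)$, then $h(F/F_0)\le k-w+\nu$.*

*Proof.* (1) The logarithmic derivative of $\phi[t]/\phi$ is $(D_1\phi)[t]/(1+t)$. Its coefficients have valuation at least $\delta$, which gives the first inequality. For the second, only indices divisible by $p$ matter. For these use $v(D_i\phi)\ge0$ and $v(i)\le\nu(i-1)$.

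(2) The residue of $z$ is the $p^k$-th power of the residue of a coordinate of $F$. So $D_{p^k}z$ is a unit. Apply (1).

For the remaining parts, let $\xi\{t\}\in F[[t]]$ be the Taylor series of $\xi\in F$ with respect to $z\mapsto z(1+t)$. We claim that for $a\ge0$,
$$h(F/F_0)\le a\iff\text{every }\xi\{t\}\text{ converges on the disc }v(t)>a .$$
The series $Z(t)=z[t]/z-1$ and $V(t)=s\{t\}/s-1$ are mutually inverse, and $\xi\{t\}=\xi[V(t)]$. If (4.1) holds for $z$, then $V(\pi_a\theta)=r\Psi^{-1}(\theta)$. This gives convergence, and also
$$v(V(t))=v(t)-\delta(F/F_0)\qquad\text{for }v(t)>a.\tag{4.3}$$
Conversely, suppose $V$ converges on the disc. It is bounded by $1$ there, because $s$ is integral over $\mathcal O_{F_0}$. Since $Z(V(t))=t$, its only zero is the simple zero at $0$. By the Newton polygon, $V(\pi_a\theta)$ is an integral constant times an invertible series. Inverting gives (4.1), which proves the claim.

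Convergence may be tested on generators of the $F_0$-algebra $F$. This gives (3). Part (4) follows from (4.3) applied to $F_1/F_0$.

For (5), take $v(t)>k-w+\nu\ge\nu$. By (1), $v(\phi\{t\}/\phi-1)\ge w+v(t)>k+\nu$. So the binomial series for the $p^k$-th root $y\{t\}/y$ converges. ∎

For a generic point $\eta$ of the special fibre of $\mathcal Y$, let $h(\eta)$ be the height of the extension given by $f$ at $\eta$. Since the ramification index is $1$, the inertia group $I$ is a $p$-group, and $F/F^I$ has purely inseparable residue extension of degree $|I|$. A coordinate at $f(\eta)$ is also a coordinate of $F^I$. Hence $h(\eta)=h(F/F^I)$.

**Proposition 4.2.** *We always have $h(\eta)\le\mu+\nu$. If $I$ is not a Sylow subgroup, then $h(\eta)\le n-1+\nu$. If $P$ is not cyclic, then $h(\eta)\le c(G)+1$.*

*Proof.* The field $F$ is a compositum of extensions of $F^I$ of degree at most $p^\mu$. So the first two assertions follow from Lemma 4.1(2),(3).

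If $P$ has two subgroups of order $p$, then $\mu\le n-1$ and $c(G)+1=\mu+\nu$. Otherwise a noncyclic $P$ is generalized quaternion, with $p=2$, $n\ge3$ and $c(G)+1=n$. It remains to treat this case when $I=P$.

Write $P=\langle\alpha,\beta\rangle$, with $\alpha$ of order $2^{n-1}$, $\beta^2=\alpha^{2^{n-2}}$ and $\beta\alpha\beta^{-1}=\alpha^{-1}$. Put $F_1=F^{\langle\alpha\rangle}$, $F_0=F^P$ and $\delta=\delta(F_1/F_0)\le1$. Choose $y\in F^\times$ such that $\alpha y/y$ is a primitive $2^{n-1}$-th root of unity. Both $y\cdot\beta y$ and $q=(y/\beta y)^{2^{n-2}}$ lie in $F_1$, and $q\cdot\beta q=1$.

By Hilbert 90, $q=\xi/\beta\xi$ for a unit $\xi$ of $F_1$. So $q\equiv1\pmod{\pi_\delta}$ by (4.2). Since $y^{2^{n-1}}=q\,(y\cdot\beta y)^{2^{n-2}}$, we get
$$\delta_{F_1}(y^{2^{n-1}})\ge\min(\delta,n-2)=\delta .$$
Lemma 4.1(5) gives $h(F/F_1)\le n-\delta$. Lemma 4.1(4) then gives $h(F/F_0)\le\max(2,n)=n$. ∎

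We also need a standard computation; compare [We, §1.3].

**Lemma 4.3.** *Suppose $F=F_0(y)$, $y^p\in F_0$ and $w=\delta_{F_0}(y^p)<1$. Then the residue extension is inseparable of degree $p$, and*
$$\delta_F(y)=w/p,\qquad\delta(F/F_0)=1-w+w/p .$$

*Proof.* Scale $y$ to be a unit. We have $w+\delta(F/F_0)=1+\delta_F(y)$. So $\delta(F/F_0)>0$, which proves the first assertion, and the two formulas are equivalent. If the residue of $y$ does not come from $F_0$, then $y$ and $y^p$ are coordinates of $F$ and $F_0$, and $w=\delta_F(y)=0$.

Otherwise, let $y_0\in F_0$ be a best approximation to $y$. Then $y=y_0(1+\pi_as)$, with $a>0$ and $s$ a coordinate. The Galois group moves $y$ to $\zeta_py$ and fixes the residue of $s$, so $a<\nu$. Hence $(1+\pi_as)^p=1+\pi_a^pz$ with $z$ a coordinate of $F_0$. Since $w<1$, it follows that $w=pa$. Differentiating gives $\delta(F/F_0)=1+a-pa$. ∎

## 5. Canonical deformations

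Call $\phi\in\mathbf M(B)$ *$a$-admissible* if $D_1\phi$ is a unit of $B[1/\pi]$ and $\phi$ has height at most $a$ at each generic point of the special fibre of the chart.

**Lemma 5.1.** *Let $\phi$ be $a$-admissible, with $a\le b$.*

1. *For any two $a$-lifts $\phi',\phi''$, there is a unique small automorphism taking $\phi'$ to $\phi''$.*
2. *If $B$ has type (i), the $a$-lifts form one orbit under the group of automorphisms congruent to the identity modulo $J_{a-\delta(\phi)}$.*

*Proof.* Put $r=\pi_a/D_1\phi$. By normality, $r$ and the coefficients of $\Psi$ in (4.1) lie in $B$. Lift them to $\tilde B$. Then
$$\tilde\phi[\tilde r\theta]/\tilde\phi\in1+x_a\tilde\Psi(\theta)+E\theta\tilde B[[\theta]] .$$
Over $A$ we have $E\in x_agA$, so this series equals $1+x_a\Psi_A(\theta)$ with $\Psi_A$ invertible. As $\theta$ runs through $gB_A$, the element $\tau_{\tilde r\theta}(\tilde\phi)$ therefore runs through exactly the $a$-lifts. This proves existence. It also proves (2), since in type (i) we can take $\tilde r$ to be $x_{a-\delta(\phi)}$ times a unit.

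For uniqueness, suppose $\tau_t\tilde\phi=\tilde\phi$. Then $t\,(D_1\tilde\phi+tD_2\tilde\phi+\cdots)=0$. The second factor is nonzero modulo $T$, so $t=0$. ∎

**Proposition 5.2.** *Let $\mathcal U\subset\mathcal Y$ be open.*

1. *Suppose $\mathcal U$ is $G$-stable and $h(\eta)\le b$ at all its generic points. Then there is a deformation $\mathcal U'$ with a map $f':\mathcal U'\to\mathcal X_A$ which on charts is isomorphic to $(B_A,\tilde f)$, for any lift $\tilde f$ of $f$ over $\mathfrak S$. The action of $G$ lifts uniquely to an action preserving $f'$.*
2. *Suppose $\phi$ is a section of $\mathbf M$ over $\mathcal U$ which is $a$-admissible on every chart, with $a\le b$. Then there is a deformation $\mathcal U'$ with a section $\phi'$ of $\mathbf M$ which on charts is isomorphic to $(B_A,\tilde\phi)$.*

*Proof.* (2) On a chart inside an overlap, identify the two lifted rings over $\mathfrak S$. By Lemma 5.1, a unique small automorphism matches the two lifts of $\phi$. Uniqueness gives the cocycle condition, so the pairs glue.

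(1) Let $z$ be the coordinate of a chart of $\mathcal X$. On the generic fibre, $f$ is tame and is ramified only at marks. So $d\log z$ generates the differentials with logarithmic poles at the marks, and $f^*z$ is $b$-admissible. A lift of $f$ is determined by the image of $z$. Thus the local pairs glue as in (2).

For $\gamma\in G$, choose local lifts $\tilde\gamma$ over $\mathfrak S$. Both $\tilde f\circ\tilde\gamma$ and $\tilde f$ lift $f$. So a unique small correction of $\tilde\gamma$ preserves $f'$. By uniqueness, these corrections glue and form a group action. ∎

## 6. Cyclic Sylow subgroups

In this section $K=K_0$, the group $P=\langle\alpha\rangle$ is cyclic, and $u>n-1$. Take $b=n+\epsilon$, with $\epsilon$ rational and $0<\epsilon<\min(1,u-n+1)$.

**Proposition 6.1.** *For a suitable choice of marks and subdivision, $\mathcal Y$ has a $G$-equivariant deformation.*

### 6.1. Two regions

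Choose a rational function $y\ne0$ on $Y$ with $\alpha y=\zeta y$, where $\zeta$ is a primitive $p^n$-th root of unity. Include the zeros and poles of $y$ and $dy$, and their translates, among the marks.

Let $w(\eta)$ be $\delta(y^{p^n})$, computed at the image of $\eta$ in $\mathcal Y/P$. On a nodal chart of $\mathcal Y/P$, the function $D_1(y^{p^n})$ is a monomial times a unit. Hence $w$ interpolates linearly when an edge is subdivided. The function $\min(w,1)$ is invariant under $N=N_G(P)$, because $N$ changes $y^{p^n}$ only by prime-to-$p$ exponents and by $p^n$-th powers.

Suppose $w=w(\eta)<1$. Applying Lemma 4.3 $n$ times shows that the inertia group at $\eta$ is $P$, and that
$$\delta_F(y)=\frac w{p^n},\qquad\delta(F/F^P)=n-w+\frac w{p^n},\qquad\delta(F^{\langle\alpha^p\rangle}/F^P)=1-w+\frac wp.\tag{6.1}$$

Choose a rational $w_0\in(1-\epsilon/2,\,1)$ different from all the values $w(\eta)$. Subdivide the edges at the points where $w=w_0$, and at the translates of these points. Define two open sets:

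* $\mathcal U_1$ is the complement of the components with $w>w_0$;
* $\mathcal U_2$ is the complement of all $G$-translates of the components with $w<w_0$.

The set $\mathcal U_1$ is $N$-stable. Its translates under $G/N$ are disjoint, because its generic points have inertia group $P$. These translates and $\mathcal U_2$ cover $\mathcal Y$. The intersection $\mathcal U_1\cap\mathcal U_2$ consists of the new components with $w=w_0$, each without its two nodes. We call these pieces *circles*.

### 6.2. A deformation of each region

On $\mathcal U_2$, a generic point with inertia group $P$ has $h(\eta)\le n-w_0+\nu\le b$, by Lemma 4.1(5). The same then holds at its translates. At all other generic points, $h(\eta)\le n-1+\nu\le b$. Proposition 5.2(1) gives a $G$-equivariant deformation $\mathcal U_2'$.

For $\mathcal U_1$, write $N=P\rtimes H$. Let $\chi:H\to\mathbb Z_p^\times$ be the character with $\beta^{-1}\alpha\beta=\alpha^{\chi(\beta)}$. Define a section of $\mathbf M$ by
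$$\mathbf y=\prod_{\beta\in H}(\beta y)^{\chi(\beta)^{-1}/|H|}.$$
Then $\alpha\mathbf y=\zeta\mathbf y$, and $\beta\mathbf y=\mathbf y^{\chi(\beta)}$ for $\beta\in H$.

The quotient $\mathbf y/y$ is a product of $\mathbb Z_p$-powers of functions on $Y/P$. At each generic point of $\mathcal U_1$, (6.1) therefore gives
$$\delta_F(\mathbf y/y)\ge\delta(F/F^P)>\delta_F(y).$$
On a chart of $\mathcal U_1$, the function $D_1y$ is a unit of $B[1/\pi]$. Away from the marks this follows from our choice of marks. A mark in $\mathcal U_1$ is fixed by $\alpha$, so it is a zero or pole of $y$, and $D_1y$ does not vanish there either.

It follows that $D_1\mathbf y$ is $D_1y$ times a unit. By Lemma 4.1(1),
$$\delta_F(\mathbf y)=w/p^n,\qquad\text{and }\mathbf y\text{ is }(\nu/p^{n-1})\text{-admissible on }\mathcal U_1.\tag{6.2}$$
Proposition 5.2(2) gives a pair $(\mathcal U_1',\mathbf y')$.

For $\gamma\in N$, write $\gamma\mathbf y=\zeta_\gamma\mathbf y^{\chi(\gamma)}$, where $\zeta_\gamma$ is a power of $\zeta$ and $\chi$ is trivial on $P$. By Lemma 2.2, both $\tilde\gamma\tilde{\mathbf y}$ and $\zeta_\gamma\tilde{\mathbf y}^{\chi(\gamma)}$ are $(\nu+\epsilon)$-lifts of $\gamma\mathbf y$. By Lemma 5.1, $\gamma$ has a unique lift to $\mathcal U_1'$ taking $\mathbf y'$ to $\zeta_\gamma\mathbf y'^{\,\chi(\gamma)}$. By uniqueness, these lifts form an action of $N$.

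### 6.3. Comparison on a circle

**Lemma 6.2.** *Let $\mathrm{Spf}\,B$ be a circle, with stabilizer $\Delta\subset N$. The restrictions of $\mathcal U_1'$ and $\mathcal U_2'$ to it are $\Delta$-equivariantly isomorphic.*

*Proof.* We have $B=R\langle s^{\pm1}\rangle$. Its ring of invariants under any subgroup of $\Delta$ has the same form, with the norm of $s$ as coordinate. Put $B_1=B^{\langle\alpha^p\rangle}$ and
$$\delta=n-w_0+w_0/p^n,\qquad\delta_1=1-w_0+w_0/p .$$
Since $1-\epsilon/2<w_0<1$, we have
$$\delta_1\le1/p+\epsilon/2,\qquad b-\delta=\epsilon+w_0-w_0/p^n\ge\delta_1.\tag{6.3}$$
The extension $B_1/B^P$ is finite free with different $\pi_{\delta_1}B_1$. So some $\kappa\in B_1$ has trace $\pi_{\delta_1}$.

Choose a lift $\tilde f$ which factors through a lift $\tilde B_1\to\tilde B$, and lift $\kappa$ to $\tilde\kappa\in\tilde B_1$. Identify $\mathcal U_2'$ on the circle with $(B_A,\tilde f)$, and $\mathcal U_1'$ with $(B_A,\tilde{\mathbf y})$. Let $\alpha'$ and $\alpha''$ be the respective actions of $\alpha$, and let $\tilde\alpha$ be a lift of $\alpha$ over $\mathfrak S$. By Lemma 5.1(2),
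$$\alpha'\equiv\tilde\alpha\pmod{J_{b-\delta}},\qquad\alpha''\equiv\tilde\alpha\pmod{J_{\nu+\epsilon-w_0/p^n}}.\tag{6.4}$$
We first show that $\alpha'$ and $\alpha''$ are conjugate by a small automorphism.

**Case $n\ge2$.** It suffices to find a $(\nu/p)$-lift $\mathbf y^*$ of $\mathbf y$ with $\alpha'\mathbf y^*=\zeta\mathbf y^*$. Indeed, (6.2) and Lemma 5.1 then give a small automorphism taking $\mathbf y^*$ to $\tilde{\mathbf y}$. By uniqueness, it conjugates $\alpha'$ to $\alpha''$.

The extension $B/B_1$ has height at most $n-1+\nu\le b$. So $\alpha^p$ has a lift fixing $B_{1,A}$. That lift preserves $\tilde f$, and hence equals $\alpha'^p$.

The element $\mathbf y^{p^{n-1}}$ comes from $\mathbf M(B_1)$. Lift it to $\mathbf M(\tilde B_1)$. This lift lies in $\tilde{\mathbf y}^{p^{n-1}}(1+J_b)$. By (2.1), it is the $p^{n-1}$-th power of a $(1+\epsilon)$-lift $\mathbf y^\circ$ of $\mathbf y$.

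Put $a=\nu+\epsilon/2$, so that $a\le\epsilon+w_0$. By (6.3), (6.4) and Lemma 5.1(2), $\alpha'\mathbf y^\circ$ is an $a$-lift of $\zeta\mathbf y$. So is $\zeta\mathbf y^\circ$, by Lemma 2.2. Hence the elements
$$\omega_i=\alpha'^i(\mathbf y^\circ)/(\zeta^i\mathbf y^\circ)$$
lie in $1+J_a$, and they satisfy $\omega_{i+1}=\omega_1\,\alpha'(\omega_i)$. Since $\alpha'^p$ fixes $B_{1,A}$, we have $\omega_p^{p^{n-1}}=1$. As $\omega_p\equiv1\pmod T$, it follows that $\omega_p=1$.

By (6.3) and (6.4), the sum $\sum_{i=0}^{p-1}\alpha'^i\tilde\kappa$ is $x_{\delta_1}$ times an $\alpha'$-invariant unit. Divide $\tilde\kappa$ by this sum. We obtain $\kappa'\in x_{\delta_1}^{-1}B_A$, fixed by $\alpha'^p$, with $\sum_{i=0}^{p-1}\alpha'^i\kappa'=1$. Put
$$m=\sum_{i=0}^{p-1}\omega_i\,\alpha'^i(\kappa')\in1+J_{a-\delta_1}.$$
Then $\omega_1\alpha'(m)=m$. Also $a-\delta_1\ge\nu-1/p=\nu/p$, by (6.3). So $\mathbf y^*=m\mathbf y^\circ$ has the required properties.

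**Case $n=1$.** Put $\ell=\nu\delta_1=\nu-w_0/p$, so that $0<\ell<\nu$. By (4.2), (6.3) and (6.4), both $\alpha'$ and $\alpha''$ are the identity modulo $x_\ell$. So each operator $\alpha'-\zeta^i$ is divisible by $x_\ell$.

The trace $\prod_{i=1}^{p-1}(\alpha'-\zeta^i)\tilde\kappa$ is therefore divisible by $x_\ell^{p-1}$. It is congruent to $x_\ell^{p-1}$ modulo $g$, so it is $x_\ell^{p-1}$ times an invariant unit. Hence
$$\xi'=x_\ell\,\frac{\prod_{i=2}^{p-1}(\alpha'-\zeta^i)\tilde\kappa}{\prod_{i=1}^{p-1}(\alpha'-\zeta^i)\tilde\kappa}$$
lies in $B_A$ and satisfies $\alpha'\xi'=\zeta\xi'+x_\ell$.

Since $\ell<\nu$, the difference $\alpha'\xi'-\xi'$ is $x_\ell$ times a unit. By Taylor's formula, $d\xi'/ds$ is a unit, so $\xi'$ is an étale coordinate. Define $\xi''$ in the same way from $\alpha''$. Then $\xi''\equiv\xi'\pmod g$. The small automorphism taking $\xi'$ to $\xi''$ conjugates $\alpha'$ to $\alpha''$.

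**Passing from $P$ to $\Delta$.** We may now assume that the two actions $\gamma\mapsto\gamma',\gamma''$ of $\Delta$ agree on $P$. Then $\gamma\mapsto\gamma''\gamma'^{-1}$ is a $1$-cocycle of $\Delta/P$ with values in the group of small automorphisms commuting with $P$. This group is complete for the filtration by congruence modulo $g\mathfrak m_A^i$. Its graded pieces are abelian and killed by $p$. Since $|\Delta/P|$ is prime to $p$, successive approximation shows that the cocycle is a coboundary. So the two actions are conjugate. ∎

*Proof of Proposition 6.1.* Induce $\mathcal U_1'$ from $N$ to $G$. Choose an isomorphism as in Lemma 6.2 for one circle in each $G$-orbit, and transport it by $G$. These isomorphisms glue the induced deformation to $\mathcal U_2'$ equivariantly. There are only two open sets, so no cocycle condition arises. ∎

## 7. Proofs of the main results

**Theorem C.** Take $K=K_0$. If $P$ is not cyclic, take $b=c(G)+1$ and apply Propositions 4.2 and 5.2(1). If $P$ is cyclic, then $c(G)=n-1$ and we apply Proposition 6.1. In both cases $\mathcal Y$ has a $G$-equivariant deformation $\mathcal Y'$.

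By Grothendieck's existence theorem, $\mathcal Y'$ is a projective marked curve over $A$ with $G$-action. Its nodes have equations $ss'=x^k$ with $x\in\pi A^\times$. So its restriction $Y'$ to $S=\mathrm{Spec}\,A[1/p]$ is smooth. The scheme $S$ is geometrically connected over $R'[1/p]$. By Lemma 2.1, the fibres at $T=0$ and $T=t_1$ are $Y$ and $Y^\sigma$. ∎

We need two further facts. First, $Y'\to Y'/G$ is ramified only along the marks that are ramified at $T=0$. This holds because the fixed scheme of each $\gamma\ne1$ is finite étale over $S$. Second, in characteristic zero the moduli stack of $G$-covers of a fixed curve with fixed branch locus is finite étale over the ground field. So a family of such covers over $S$ becomes constant on a finite étale cover of $S$.

**Theorem A.** Fix any embedding $\overline{\mathbb Q}\subset\overline K_0$, and let $\sigma\in\Gamma_{K_0}^u$ with $u>c(G)$. In the family above, $Y'/G$ has genus zero and three disjoint branch sections. It is therefore $(\mathbb P^1_S;0,1,\infty)$. Hence $f^\sigma\cong f$. This proves the first assertion.

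For the second, let $\mathcal Y^{\rm st}$ be the stable model of $Y$ marked by its ramification points. Forget the other marks of $\mathcal Y'$ and stabilize [Kn]. Let $A^*$ be the normalization of $A$ in a connected finite étale cover of $S$ that trivializes the family. It is a complete local normal domain with residue field $\overline{\mathbb F}_p$.

Isom-schemes of stable marked curves are finite and unramified, so the trivialization extends over $A^*$. Specialize it at points above $T=0$ and $T=t_1$, and compare the results. This gives an isomorphism $(\mathcal Y^{\rm st})^\sigma\to\mathcal Y^{\rm st}$ of models of $G$-covers which is the identity on the special fibre. Since the Isom-scheme is unramified, this isomorphism is unique and is defined over $R$.

By uniqueness, these isomorphisms form a descent datum for the normal subgroup $\bigcup_{u>c(G)}\mathrm{Gal}(L/K_0)^u$. So $f$ descends to its fixed field $L_0$, which has break $\le c(G)$. The group $\mathrm{Gal}(L/L_0)$ acts trivially on the stable reduction. Hence the descended cover has stable reduction over $L_0$ [O3, Proposition 2.9]. ∎

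**Corollary B.** For a finite Galois extension of $K_0$ with group $\Gamma$, the different has valuation
$$\int_{-1}^\infty\big(1-|\Gamma^u|^{-1}\big)\,du .$$
If the break is at most $c$, with $c\ge0$, this is less than $c+1$. Part (1) now follows from Theorem A, together with Beckmann's theorem for $p\nmid|G|$.

For (2), we may ignore maps with at most two branch points, which are defined over $\mathbb Q$. The field of moduli of any other Belyi map of degree at most $d$ lies in that of its Galois closure. The group of that closure embeds in $S_d$, so $\mu\le\lfloor\log_pd\rfloor$. Bounds on breaks pass to composita, and primes $p>d$ are unramified. The asymptotic estimate follows from the prime number theorem. ∎

**Theorem D.** Enlarge $\Sigma$ so that it is nonempty and $(X,\Sigma)$ is stable. Mark its preimage in $Y$. Then $\mathcal X$ is obtained from $X_R$ by successively blowing up ideals $(z,\pi^k)$ at smooth points of the special fibre. Here $z$ is a local parameter which vanishes on the mark through the point, if there is one.

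Perform the corresponding blow-ups $(\tilde z,x^k)$ on $X_{\mathfrak S}$, with $\tilde z$ vanishing on the corresponding mark. This gives a lift of $\mathcal X$ of the kind required in §3. Over $S$, it is the constant marked curve $(X,\Sigma)$.

Take $b=\mu+\nu$, which is less than $(u+1)/e$. Propositions 4.2 and 5.2(1) give a $G$-equivariant deformation $\mathcal Y'$ with a $G$-invariant map to $\mathcal X_A$. After algebraization, this is a family over $S$ of $G$-covers of $X$ unramified outside $\Sigma$. Its fibres at $T=0$ and $T=t_1$ are $f$ and $f^\sigma$. They are therefore isomorphic. ∎
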